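\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemsub}[equation]{Lemma}
\newtheorem{propsub}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exa}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\Sig}{\mathfrak{S}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fo}{\mathscr{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
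\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\vphi}{\varphi}
\newcommand{\kbar}{\bar k}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\gr}{gr}

\title[Classification of flat formal groups]{The classification of flat commutative formal groups over complete regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a complete regular local ring with perfect residue field of characteristic $p$, for instance a $p$-adic discrete valuation ring of any ramification. We classify all flat commutative formal $p$-groups over $R$ by profinite Frobenius modules over the Breuil--Kisin ring $\Sig$. There is no condition on $p$, and none on the height, order or dimension of the group. The main step is an extension of Honda's theory of formal Lie groups to an arbitrary oriented prism. It also gives formulas for the logarithm and the points of a group in terms of its module.
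\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Fix a prime $p$ and a perfect field $k$ of characteristic $p$, and put $W:=W(k)$ and $K_0:=W[\frac1p]$. For $r\geq0$ let $\Sig:=W[[u_1,\dots,u_r]]$ and $J:=(u_1,\dots,u_r)$, and let $\vphi$ be the Frobenius lift on $\Sig$ with $\vphi(u_i)=u_i^p$. Choose $E\in\Sig$ with constant term $p$, and set $R:=\Sig/E\Sig$. Every complete regular local ring with residue field $k$ arises in this way. The main example is $R=\fo_K$ for a finite totally ramified extension $K/K_0$, where $r=1$ and $E$ is an Eisenstein polynomial.

Over $k$, Dieudonn\'e theory is not confined to finite group schemes and $p$-divisible groups. In the form given by Fontaine \cite[Ch.~III]{Fon77}, it classifies all commutative formal $p$-groups by profinite modules. Over $\fo_K$, Breuil's conjecture \cite{Bre98}, whose last case $p=2$ was settled by Kim \cite{Kim12}, Lau \cite{Lau14} and Liu \cite{Liu13}, describes $p$-divisible groups and finite flat group schemes by finitely generated Frobenius modules over $\Sig$. Our main result is that the whole of Dieudonn\'e theory extends to $R$. (See \S\ref{subsec:formal} and Definition~\ref{def:kisin} for the terminology.)

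\begin{thm}\label{thm:intro}
The category of flat commutative formal $p$-groups over $R$ is anti-equivalent, as an exact category, to the category of triples $(\gM,\vphi,\psi)$ of the following kind: $(\gM,\vphi)$ is an inverse limit of Frobenius modules of finite length over $\Sig$ with $\Tor_i^\Sig(W,\gM)=0$ for $i>0$, and $\psi:\gM\to\vphi^*\gM$ is a continuous linear map with
\[
\psi\circ(1\otimes\vphi)=E,\qquad (1\otimes\vphi)\circ\psi=E.
\]
If $G$ corresponds to $\gM$, then
\[
G(R)=\Hom_{\Sig,\vphi}\big(\gM,\;K_0[[u_1,\dots,u_r]]/\Sig\big).
\]
\end{thm}

For $R=\fo_K$ the condition on $\Tor$ says that $\gM$ has no $u$-torsion. So the two equivalences in Breuil's conjecture are parts of a single one, obtained by dropping finite generation. The new objects include all formal Lie groups of infinite height, such as the formal groups of N\'eron models with additive reduction. By Cartier duality the theorem also classifies flat commutative unipotent affine groups over $\Spf R$, of finite type or not, and Tate module schemes.

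For formal Lie groups we prove a more explicit result over a much more general base (Theorem~\ref{thm:prism}). For any oriented prism $(A,E)$, the formal group laws over $A/E$ are classified by the matrices
\[
U=E-C_1T-C_2T^2-\cdots
\]
over the skew power series ring $A[[T]]$, and in the $p$-torsion-free case the logarithm is read off from $U$ by a linear recursion. For $(A,E)=(W,p)$ these matrices are Honda's types \cite{Hon70}.

We now compare this with earlier work. Fontaine \cite[Ch.~IV]{Fon77} classified smooth formal $p$-groups of finite dimension and any height over $\fo_K$ when the ramification index is less than $p-1$. Bondarko and Vostokov \cite{BV03} treated formal Lie groups in arbitrary ramification, using invariants of a different kind. For $p$-divisible groups and finite flat group schemes, the equivalence in Theorem~\ref{thm:intro} is due to Breuil \cite{Bre00}, Kisin \cite{Kis06,Kis09}, Kim, Lau and Liu over $\fo_K$, and to Vasiu--Zink \cite{VZ10} and Lau \cite{Lau10,Lau14} over general $R$. In finite height, Theorem~\ref{thm:prism} has predecessors for particular prisms, such as \cite{Zin01b,CL17}. Prismatic Dieudonn\'e theory and sheared displays \cite{ALB23,GM24,MM25,HL26} allow far more general bases than ours, but the groups they classify are again $p$-divisible or finite. Thus what is new in Theorem~\ref{thm:intro} is the absence of any finiteness hypothesis. For $p$-divisible and finite groups we contribute only a different proof and the explicit formulas. We do not discuss Dieudonn\'e crystals.

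Let us explain the difficulty and our approach. The proofs in \cite{Kis06,Kim12,Liu13} rest on the Tate module, and the proof in \cite{Lau14} rests on windows of finite rank. Neither is available even for $\widehat{\mathbb G}_a$ over $\fo_K$, which has no torsion points and whose module is $\prod_{n\geq0}\Sig/\vphi^n(E)$. We use instead the Cartier module $M$ of a formal Lie group. The ring $\Sig$ acts on $M$ through a map $\kappa:\Sig\to W(R)$, and $\kappa(E)$ is the Verschiebung of a unit $\varepsilon$; this fact is familiar from \cite{VZ10,Lau10}. It means that $E$ acts on $M$ as $V\varepsilon F$. As $V$ is injective, the operator $F$, and then the whole Cartier ring, can be recovered from $\Sig$ and $V$. So $M$ is nothing more than a right $\Sig[[T]]$-module with $T=V$. It is the cokernel of a square matrix $U$ acting on columns, and $\gM$ is the cokernel of the same matrix acting on rows.

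Next we add an \'etale part. As in \cite{Zin01a}, this amounts to computing the points of the connected part. We do so along the $J$-adic filtration, on whose graded pieces $U$ acts as $p$. No divided powers appear, and $p=2$ needs no special care. Finally we resolve a flat group by smooth ones, following the pattern of \cite{Beg80} and \cite[\S2.3]{Kis06}. Here formal Lie groups of infinite dimension are needed; such groups also appear in the recent work of Kothari and Mundinger \cite{KM26} on Cartier theory.

We review Cartier theory in \S\ref{sec:cartier} and formal groups in \S\ref{sec:formal}. The results are stated in \S\ref{sec:statements} and proved in \S\ref{sec:proofs}. All groups are commutative.

\section{Review: Cartier theory}\label{sec:cartier}
In this section $R$ is any $\Z_{(p)}$-algebra. A \emph{formal Lie group} over $R$ is a group structure on the functor $\fa\mapsto\fa^{(I)}$ on nilpotent $R$-algebras, where $I$ is any set.

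We write ${}^Fw$ and ${}^Vw$ for the Frobenius and Verschiebung of $w\in W(R)$. The $p$-typical Cartier ring $\EE_R$ is topologically generated by $W(R)$, $F$ and $V$, and in it we have
\[
Fw={}^Fw\,F,\qquad wV=V\,{}^Fw,\qquad VwF={}^Vw,\qquad FV=p.
\]
A Cartier module $M$ is \emph{$V$-reduced} if $V$ is injective on $M$ and $M=\varprojlim M/V^nM$. A \emph{$V$-basis} is a family in $M$ which lifts an $R$-basis of $M/VM$. Let $\widehat W(\fa)$ be the group of Witt vectors over $\fa$ with finitely many nonzero components.

\begin{thm}[Cartier; see {\cite[Ch.~IV]{Zin84}}]\label{thm:cartier}\hfill
\begin{enumerate}
\item The module of $p$-typical curves $M(G)=\Hom(\widehat W,G)$ gives an equivalence from formal Lie groups to $V$-reduced Cartier modules with $M/VM$ free. We have $M(G)/VM(G)=\Lie G$, and base change corresponds to the completed tensor product.
\item \textup{(\cite[4.39]{Zin84})} Let $c_{n,ij}\in W(R)$ for $n\geq 0$ and $i,j\in I$, with $c_{n,ij}=0$ for almost all $i$ when $n,j$ are fixed. There is a $V$-reduced Cartier module with a $V$-basis $(\gamma_i)_{i\in I}$ such that $F\gamma_j=\sum_{n,i}V^nc_{n,ij}\gamma_i$.
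\item The evaluation pairing $M(G)\times\widehat W(\fa)\to G(\fa)$ satisfies
\[
\langle\gamma,[a]\rangle=\gamma(a),\qquad \langle w\gamma,x\rangle=\langle\gamma,wx\rangle,\qquad \langle V\gamma,x\rangle=\langle\gamma,{}^Fx\rangle .
\]
For a $V$-basis $(\gamma_i)$, the map $(a_i)\mapsto\sum\gamma_i(a_i)$ is a bijection $\fa^{(I)}\to G(\fa)$.
\end{enumerate}
\end{thm}

\section{Review: formal groups and profinite modules}\label{sec:formal}
We return to $R=\Sig/E\Sig$. Its maximal ideal is $\m=JR$, and we put $R_N:=R/\m^N$. Let $\Gamma:=\Gal(\kbar/k)$. The letter $k'$ denotes a finite Galois extension of $k$ in $\kbar$. We write $\Sig_{k'}$ and $R_{k'}$ for the corresponding unramified extensions, and $R^{\sh}:=\varinjlim R_{k'}$.

\subsection{Profinite modules}\label{subsec:profinite}
A module is called \emph{profinite} if it is an inverse limit of discrete modules of finite length. Maps between topological modules are always assumed continuous. Profinite modules over a profinite ring form an abelian category. Products of copies of the ring, called \emph{topologically free} modules, are projective in it, and Nakayama's lemma holds \cite[\S0]{SGA3}. A family of elements is \emph{null} if it tends to $0$.

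A profinite $R$-module $\omega$ is topologically free if and only if $\Tor_1^R(k,\omega)=0$. This group equals $\Tor_1^\Sig(W,\omega)$, since both are Koszul homology for $u_1,\dots,u_r$. The map $\vphi:\Sig\to\Sig$ is finite free, so $\vphi^*$ is exact and preserves profinite modules.

\subsection{Formal groups}\label{subsec:formal}
A \emph{formal group} over $R$ is the formal spectrum of a profinite Hopf algebra. It is \emph{flat} if this algebra is topologically free, and flatness of morphisms is also meant topologically. A flat formal group $G$ is an extension of an \'etale group by its identity component $G^0$. We call $G$ a \emph{$p$-group} if the discrete $\Gamma$-module $G(\kbar)$ is $p$-primary torsion. We call $G$ \emph{smooth} if $G^0$ is a formal Lie group. From now on, a formal Lie group over this $R$ means a compatible system of formal Lie groups over the $R_N$; in finite dimension this is the notion of \S\ref{sec:cartier}. We write $G(R^{\sh}):=\varinjlim G(R_{k'})$.

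We use the following standard facts; see \cite[\S\S1--2]{SGA3} and \cite[Ch.~I]{Fon77}.
\begin{enumerate}
\item[(a)] Monomorphisms are closed immersions. If $G'\subset G$ are flat formal groups, then $G/G'$ is a flat formal group and $G\to G/G'$ is a faithfully flat $G'$-torsor \cite[2.4]{SGA3}. These are the short exact sequences.
\item[(b)] Formal groups over $k$ form an abelian category, whose epimorphisms are the faithfully flat maps. Such a group is smooth if and only if its Frobenius is an epimorphism.
\item[(c)] Smoothness of a flat formal group, and faithful flatness of a map between flat formal groups, can be checked over $k$. (One lifts coordinates, respectively a topological basis.)
\end{enumerate}
In particular, the quotient of a smooth group by a flat subgroup is smooth.

\begin{lemsub}\label{lem:pairs}
The functor $G\mapsto(G^0,G(R^{\sh}))$ is an equivalence from smooth formal $p$-groups to pairs $(H,P)$, where $H$ is a formal Lie group and $P\supset H(R^{\sh})$ is a discrete $\Gamma$-module such that $P/H(R^{\sh})$ is $p$-primary torsion.
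\end{lemsub}
\begin{proof}
By smoothness $G(R_{k'})\to G(k')$ is surjective. So over $R_{k'}$, the union of the components of $G$ which have a $k'$-point is the pushout of $G^0\leftarrow G^0(R_{k'})\to G(R_{k'})$, where the last two groups are constant. Conversely, given $(H,P)$, form the pushout of $H\leftarrow H(R_{k'})\to P^{\Gal(\kbar/k')}$ over $R_{k'}$. It is a disjoint union of copies of $H$ with a semilinear action of $\Gal(k'/k)$, so it descends to $R$. Taking the union over $k'$ gives a quasi-inverse.
\end{proof}

\begin{lemsub}\label{lem:embed}
Every flat formal $p$-group $G$ is a closed subgroup of a smooth formal $p$-group.
\end{lemsub}
\begin{proof}
Let $\mathcal D_N:=\Hom_R(\fo(G^0),R_N)$ be the algebra of distributions. It is commutative and free over $R_N$, so the multiplicative groups $1+\mathcal D_N\otimes\fa$ define a formal Lie group $L^0$. Regarding a point as a distribution gives a monomorphism $G^0\to L^0$. Then $G$ embeds in the pushout $(G\times L^0)/G^0$, which is an extension of $G/G^0$ by $L^0$.
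\end{proof}

\subsection{\'Etale groups}\label{subsec:etale}
Put $Q_0:=W(\kbar)\otimes\Qp/\Zp$, a discrete $\Gamma$-module. By Lang's theorem, $\Lambda\mapsto D=\Hom_\Gamma(\Lambda,Q_0)$ is an exact anti-equivalence from discrete $p$-primary torsion $\Gamma$-modules to inverse limits of $W$-modules of finite length with a bijective semilinear $\vphi$. Its inverse is $D\mapsto\Hom_{W,\vphi}(D,Q_0)$.

For any set $I$, the module $Q_0^{(I)}$ is injective among discrete $\Gamma$-modules. Indeed, it is divisible, so for finitely generated $\Lambda$ we have $\Ext^1_\Gamma(\Lambda,Q_0^{(I)})=H^1(\Gamma,\Hom(\Lambda,Q_0^{(I)}))$. This vanishes by Hilbert 90, because the coefficients form a torsion $W(\kbar)$-module with a discrete semilinear action.

\section{Statement of the main result}\label{sec:statements}

\begin{defn}\label{def:kisin}
A \emph{profinite $\vphi$-module} is an inverse limit $\gM$ of $\Sig$-modules of finite length with a $\vphi$-semilinear endomorphism. We put
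\[
\omega(\gM):=\coker(1\otimes\vphi:\vphi^*\gM\to\gM).
\]
A \emph{profinite Kisin module} is a profinite $\vphi$-module with a linear map $\psi:\gM\to\vphi^*\gM$ whose two composites with $1\otimes\vphi$ are multiplication by $E$. It is \emph{$u$-flat} if $\Tor_i^\Sig(W,\gM)=0$ for all $i>0$. It is \emph{smooth} if $1\otimes\vphi$ is injective and $\omega(\gM)$ is topologically free over $R$.
\end{defn}
Profinite Kisin modules form an abelian category. When $1\otimes\vphi$ is injective, $\psi$ is determined by $\vphi$ and can be ignored. Smooth modules are $u$-flat (\S\ref{subsec:structure}). Here is the precise form of Theorem~\ref{thm:intro}.

\begin{thm}\label{thm:main}
There is an anti-equivalence $G\mapsto\gM(G)$ from flat formal $p$-groups over $R$ to $u$-flat profinite Kisin modules. It and its quasi-inverse are exact. Moreover:
\begin{enumerate}
\item\label{main:smooth} $\omega(\gM(G))$ is the cotangent module $\omega_G$ at the origin, and $G$ is smooth if and only if $\gM(G)$ is smooth.
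\item\label{main:points} There is a natural isomorphism $G(R)\cong\Hom_{\Sig,\vphi}(\gM(G),K_0[[u_1,\dots,u_r]]/\Sig)$, where the target is a product of discrete copies of $K_0/W$.
\item\label{main:pdiv} $G$ is a $p$-divisible group if and only if $\gM(G)$ is finite free over $\Sig$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:affine}
The category of flat affine group schemes $H$ over $\Spf R$ such that $\Hom(H_{\kbar},\mathbb G_m)$ is $p$-primary torsion is equivalent to the category of $u$-flat profinite Kisin modules.
\end{cor}
\begin{proof}
These are the Cartier duals of the flat formal $p$-groups \cite[2.2]{SGA3}, since a flat $R_N$-module is free.
\end{proof}

\begin{cor}\label{cor:embed}
Every flat formal $p$-group $G$ is a closed subgroup of a smooth one $L$ with $G(\kbar)=L(\kbar)$ and $\Lie G_k=\Lie L_k$.
\end{cor}

Next we state the relation with Galois representations. Let $R=\fo_K$, let $\pi$ be the image of $u$, and let $C$ be the completed algebraic closure of $K$. Fix a system $\pi^\flat=(\pi^{1/p^n})_n\in\fo_C^\flat$ and put $K_\infty:=K(\pi^{1/p^\infty})$. We view $\Ainf:=W(\fo_C^\flat)$ as an $\Sig$-algebra by $u\mapsto[\pi^\flat]$, so that $\Ainf/E=\fo_C$.

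\begin{prop}\label{prop:galois}
Let $G$ be a smooth formal $p$-group of finite dimension over $\fo_K$. For every $n$ there is a natural $\Gal(\overline K/K_\infty)$-equivariant isomorphism
\[
G(\fo_C)[p^n]\cong\Hom_{\Sig,\vphi}(\gM(G),W_n(\fo_C^\flat)),
\]
where $W_n(\fo_C^\flat)$ has the $u$-adic topology. In particular $T_p(G)\cong\Hom_{\Sig,\vphi}(\gM(G),\Ainf)$.
\end{prop}

\begin{rmk}
For finite free $\gM$, the group $\Hom_{\Sig,\vphi}(\gM,\Ainf)$ is the representation $T^*_\Sig(\gM)$ of \cite{Kim12}, by \cite[A.1.2, B.1.8]{Fon90}. Since $T^*_\Sig$ is fully faithful \cite[2.1.12]{Kis06}, our functor agrees with Kim's on $p$-divisible groups. By exactness and Raynaud's embedding theorem \cite[3.1.1]{BBM82}, it agrees with his on finite flat group schemes too. None of these results is used in the proofs below.
\end{rmk}

Finally we state the theorem over prisms. Let $A$ be a $\delta$-ring with Frobenius $\vphi$. Let $E\in A$ be a nonzerodivisor such that $\delta(E)$ is a unit and $(p,E)$ lies in the Jacobson radical. Any oriented prism in the sense of \cite{BS22} is such a pair. Let $A[[T]]$ be the ring of series $\sum a_nT^n$ with $Ta=\vphi(a)T$. A right $A[[T]]$-module $M$ is \emph{$T$-reduced} if $T$ is injective on $M$ and $M=\varprojlim M/MT^n$.

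\begin{thm}\label{thm:prism}\hfill
\begin{enumerate}
\item\label{prism:equiv} Formal Lie groups over $A/E$ are equivalent to $T$-reduced right $A[[T]]$-modules $M$ for which $M/MT$ is a free $A/E$-module.
\item\label{prism:types} Each matrix $U=E-\sum_{n\geq1}C_nT^n$ with $C_n\in M_d(A)$ defines a formal Lie group $G_U$ of dimension $d$, and every formal Lie group of dimension $d$ arises in this way. If $U'$ has size $d'$ and $\mathcal M:=M_{d'\times d}(A[[T]])$, then
\[
\Hom(G_U,G_{U'})=\{X\in\mathcal M: XU\in U'\mathcal M\}/U'\mathcal M .
\]
\item\label{prism:log} If $A/E$ has no $p$-torsion, then $G_U$ has a coordinate system with logarithm $\sum_{n\geq0}L_nx^{(p^n)}$. Here $x^{(p^n)}$ is the column $(x_i^{p^n})_i$, and $L_n\in M_d((A/E)[\frac1p])$ is given by
\[
L_0=1,\qquad \vphi^n(E)\,L_n=\sum_{i=1}^nL_{n-i}\,\vphi^{n-i}(C_i).
\]
\end{enumerate}
\end{thm}

\begin{exa}
For any $c\in\Sig=W[[u]]$, the series
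\[
\sum_{n\geq0}\frac{c\,\vphi(c)\cdots\vphi^{n-1}(c)}{\vphi(E)\,\vphi^2(E)\cdots\vphi^n(E)}\bigg|_{u=\pi}x^{p^n}
\]
is the logarithm of a formal group law over $\fo_K$. Its module is $\Sig[[T]]/\Sig[[T]](E-cT)$, with $\vphi$ given by left multiplication by $T$. For $c=1$ this is $(\Sig,E\vphi)$, the module of $\mu_{p^\infty}$. For $c=0$ it is $\prod_n\Sig/\vphi^n(E)$, and the group is $\widehat{\mathbb G}_a$.
\end{exa}

\section{Proof of the main results}\label{sec:proofs}
We first prove Theorem~\ref{thm:prism}. We then prove Theorem~\ref{thm:main} for formal Lie groups, for smooth groups, and for flat groups, in that order.

\subsection{Proof of Theorem~\ref{thm:prism}}\label{subsec:prism}
In this subsection $R:=A/E$. The $\delta$-structure gives a ring map $\kappa:A\to W(A)\to W(R)$ with $\kappa(\vphi(a))={}^F\kappa(a)$ and $\kappa(a)=(a,\delta(a),\dots)\bmod E$. The $n$th ghost component of $\kappa(a)$ is $\vphi^n(a)\bmod E$. Thus $\kappa(E)={}^V\varepsilon$, where the initial component $\varepsilon_0$ is a unit. The $n$th ghost component of $\varepsilon$ is congruent to $\varepsilon_0^{p^n}$ modulo $p$, so it is a unit. Hence $\varepsilon\in W(R)^\times$. Put $F':=\varepsilon F\in\EE_R$, so that
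\begin{equation}\label{eqn:key}
VF'=\kappa(E).
\end{equation}
We make a $V$-reduced Cartier module $M$ into a $T$-reduced right $A[[T]]$-module by
\[
m\cdot\sum a_nT^n:=\sum V^n\kappa(a_n)m .
\]
This is an action because $\kappa(a)V=V\kappa(\vphi(a))$.

\begin{lemsub}\label{lem:ff}
Every $A[[T]]$-linear map $f:M\to M'$ of $V$-reduced Cartier modules is $\EE_R$-linear.
\end{lemsub}
\begin{proof}
The map $f$ commutes with $V$ and $\kappa(A)$. By \eqref{eqn:key} and the injectivity of $V$, it commutes with $F'$. Since $A\to R$ is surjective, any $w\in W(R)$ can be written as $\kappa(a_0)+{}^V(w_1\varepsilon)=\kappa(a_0)+Vw_1F'$ with $a_0\in A$ and $w_1\in W(R)$. Iterating gives
\[
w=\sum_{i<n}V^i\kappa(a_i)F'^{\,i}+V^nw_nF'^{\,n}.
\]
So $f(wm)-wf(m)\in V^nM'$ for all $n$, and $f$ commutes with $W(R)$. It then commutes with $F=\varepsilon^{-1}F'$, and with all of $\EE_R$ by $V$-adic continuity.
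\end{proof}

We record a simple observation. Let $P$ be an $A$-module without $E$-torsion, and let $U$ be an endomorphism of the right module $P[[T]]$ which is $E$ modulo $T$. Then $U$ is injective modulo every $T^n$. Therefore
\begin{equation}\label{eqn:reduced}
M:=P[[T]]/UP[[T]]\ \text{ is $T$-reduced, and }\ M/MT=P/EP .
\end{equation}

Now let $M$ be $T$-reduced, and let $(\gamma_i)_{i\in I}$ lift an $R$-basis of $M/MT$. By completeness we can write
\begin{equation}\label{eqn:structure}
\gamma_jE=\sum_{n\geq1}\sum_i\gamma_i\,C_{n,ij}T^n
\end{equation}
with $C_{n,ij}\in A$ and finite inner sums. Let $U=E-\sum C_nT^n$, and let $M_U$ be its cokernel on $A^{(I)}[[T]]$. The map $M_U\to M$ is bijective modulo $T$, hence bijective by \eqref{eqn:reduced}. By Theorem~\ref{thm:cartier}(2) there is a $V$-reduced Cartier module $M'$ with a $V$-basis $(\gamma_i')$ such that
\[
F\gamma'_j=\sum_{n\geq1}\sum_iV^{n-1}\,{}^{F^{n-1}}\!(\varepsilon^{-1})\,\kappa(C_{n,ij})\,\gamma'_i .
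\]
Applying $V\varepsilon$ shows that the $\gamma'_i$ satisfy \eqref{eqn:structure}. So $M'\cong M_U\cong M$ as $A[[T]]$-modules. With Lemma~\ref{lem:ff} and Theorem~\ref{thm:cartier}(1), this proves \eqref{prism:equiv}. Part \eqref{prism:types} follows, since the displayed group is $\Hom(M_U,M_{U'})$.

For \eqref{prism:log}, the logarithm of a $p$-typical curve has the form $\sum l_nt^{p^n}$; we record it as $\sum l_nT^n$. The operator $V$ shifts the $l_n$, and a Witt vector multiplies $l_n$ by its $n$th ghost component. So we get an $A[[T]]$-linear map $M_U\to R[\frac1p]^d[[T]]$. Let $L=\sum L_nT^n$ be the matrix whose columns are the images of the $\gamma_j$. Then $L_0=1$ and $LU=0$, which is the stated recursion. For $n\geq1$ the element $\vphi^n(E)$ is $p$ times a unit of $R$, because $\kappa(E)={}^V\varepsilon$. The coordinates are $(x_j)\mapsto\sum\gamma_j(x_j)$. \qed

\subsection{Formal Lie groups over $R$}\label{subsec:lie}
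From now on $R=\Sig/E\Sig$ as in \S\ref{sec:intro}. Let $\A:=\Sig[[T]]$ with the product topology; it is a profinite ring. For a set $I$, let $\A^{\langle I\rangle}$ be the right module of null columns, and let $\A^I$ be the left module of all rows. By a \emph{matrix} we now mean a matrix over $\A$ each of whose columns is null. The $I'\times I$ matrices are exactly the maps $\A^{\langle I\rangle}\to\A^{\langle I'\rangle}$. They are also exactly the maps $\A^{I'}\to\A^I$.

A \emph{type} is a square matrix $U$ with constant term $E\cdot1$. It is injective on columns. It is injective on rows too, since it acts on $\A^IT^n/\A^IT^{n+1}$ as $\vphi^n(E)$. A \emph{morphism of types} $U\to U'$ is a pair of matrices $(X,Y)$ with
\[
XU=U'Y,
\]
taken modulo the pairs $(U'Z,ZU)$. By the two injectivity statements, $X$ and $Y$ determine each other. They have the same constant term.

\begin{lemsub}\label{lem:types}
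There is an equivalence $U\mapsto G_U$ from types to formal Lie groups over $R$.
\end{lemsub}
\begin{proof}
We apply Theorem~\ref{thm:prism} to $(\Sig/J^N,E)$. Let $P_N$ be the $p$-adic completion of $(\Sig/J^N)^{(I)}$; then $P_N/EP_N=R_N^{(I)}$. By \eqref{eqn:reduced}, the cokernel $M_{U,N}$ of $U$ on $P_N[[T]]$ defines a formal Lie group $G_{U,N}$ over $R_N$. The map $M_{U,N+1}\to M_{U,N}$ is $\EE_{R_{N+1}}$-linear by Lemma~\ref{lem:ff}. It gives a map $G_{U,N+1}\otimes R_N\to G_{U,N}$ which is bijective on Lie algebras, hence an isomorphism. This defines $G_U$.

For any formal Lie group $G$ put $M(G):=\varprojlim M(G_{R_N})$. The transition maps are surjective. So $M(G)$ is $T$-reduced with $M(G)/M(G)T=\varprojlim\Lie G_{R_N}$, and $M(G_U)=\A^{\langle I\rangle}/U\A^{\langle I\rangle}$. Each $M(G_{R_N})/V^n$ is killed by an open ideal of $\A$, so every family $(\gamma_i)_{i\in I}$ in $M(G)$ defines a map $\A^{\langle I\rangle}\to M(G)$. If the $\gamma_i$ lift a basis of $\Lie G_k$, this map is surjective modulo $T$, hence surjective. Expanding the elements $\gamma_jE\in M(G)T$ gives a type $U$ and compatible maps $M_{U,N}\to M(G_{R_N})$. They are bijective modulo $T$, so $G\cong G_U$.

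A homomorphism $G_U\to G_{U'}$ is a compatible system of $\A$-linear maps $M_{U,N}\to M_{U',N}$. Lifting the images of the generators gives a matrix $X$, unique modulo matrices $U'Z$, such that $XU$ has the form $U'Y$. Conversely, any such $X$ defines a compatible system.
\end{proof}

Left multiplication by $T$ makes $\A^I$ a profinite $\vphi$-module. We put
\[
\gM_U:=\A^I/\A^IU .
\]
A map of profinite $\vphi$-modules $\gM_{U'}\to\gM_U$ is the same as an $\A$-linear map. As $\A^{I'}$ is projective, it is given by a matrix $Y$, unique modulo matrices $ZU$, such that $U'Y$ has the form $XU$. Hence
\begin{equation}\label{eqn:transpose}
\Hom(G_U,G_{U'})=\Hom(\gM_{U'},\gM_U).
\end{equation}
Since $X\equiv Y$ modulo $T$, the module $\omega(\gM_U)=R^I$ is naturally the cotangent module of $G_U$.

\subsection{Points}\label{subsec:points}
Let $B$ be an $\Sig$-algebra with a Frobenius lift $\vphi$ compatible with that of $\Sig$. Let $\fb\supset JB$ be an ideal such that $\vphi(\fb)\subset\fb^2$ and each $B/\fb^N$ is $p$-torsion-free and $p$-adically complete. Let $\fa_N$ be the image of $\fb$ in $B/(E,\fb^N)$, which is a nilpotent $R_N$-algebra. Put
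\[
G_U(\fb):=\varprojlim_NG_U(\fa_N),\qquad Q_\fb:=\varprojlim_N\big((\fb/\fb^N)\otimes\Qp/\Zp\big).
\]
The terms of the second limit are discrete left $\A$-modules with $T=\vphi$. The group $\Hom_{\Sig,\vphi}(\A^I,Q_\fb)$ consists of the null columns in $Q_\fb$. The type $U$ acts on it, with kernel $\Hom_{\Sig,\vphi}(\gM_U,Q_\fb)$.

\begin{propsub}\label{prop:points}
The action of $U$ on $\Hom_{\Sig,\vphi}(\A^I,Q_\fb)$ is surjective. There is an isomorphism $\Hom_{\Sig,\vphi}(\gM_U,Q_\fb)\cong G_U(\fb)$, natural in $U$ and in $(B,\fb)$.
\end{propsub}
\begin{proof}
The groups $G_U(\fa_N)$ have surjective transition maps, so it suffices to treat one $N$. Thus we assume $\fb^N=0$, and write $\fa=\fa_N$ and $\gr^n=\fb^n/\fb^{n+1}$.

Let $S$ be the group of $p$-adically null columns in $\fb$, filtered by the powers of $\fb$. For $n\geq 1$, both $J$ and $\vphi$ carry $\fb^n$ into $\fb^{n+1}$. So $U$ acts as $p$ on the graded pieces of $S$, and these have no $p$-torsion. It follows that $U$ is bijective on $S[\frac1p]$, and that $S/US$ has graded pieces $(\gr^n/p)^{(I)}$. The sequence $0\to S\to S[\frac1p]\to Q_\fb^{(I)}\to0$ then shows that $U$ is surjective on $Q_\fb^{(I)}$, with kernel isomorphic to $S/US$. It remains to identify $S/US$ with $G_U(\fa)$.

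Let $y\in\fb^n$ with $n\geq1$, and let $(y_0,y_1,\dots)\in W(B)$ have ghost components $\vphi^i(y)$. We have
\[
p^iy_i=\vphi^i(y)-\sum_{j<i}p^jy_j^{p^{i-j}},
\]
so $y_i\in\fb^{2^in}$ by induction. Hence $\kappa(y)\in\widehat W(\fa^n)$, and $\kappa(y)\equiv[y]$ modulo $\widehat W(\fa^{n+1})$. By Theorem~\ref{thm:cartier}(3) we have $\langle\gamma a,\kappa(y)\rangle=\langle\gamma,\kappa(ay)\rangle$ for all $\gamma\in M(G_U)$ and $a\in\A$.

The element $E$ acts as $p$ on each $\gr^n$, so it is a nonzerodivisor on each $B/\fb^n$. Therefore $\fa^n/\fa^{n+1}=\gr^n/p$, and $G_U(\fa)$ also has graded pieces $(\gr^n/p)^{(I)}$. In particular it is killed by $p^N$. Let $(\gamma_i)$ be the standard generators of $M(G_U)$. Then
\[
S\to G_U(\fa),\qquad (s_i)\mapsto\sum_i\langle\gamma_i,\kappa(s_i)\rangle
\]
is a finite sum. It kills $US$, because $\sum_i\gamma_iU_{ij}=0$. It induces the identity on the graded pieces, so $S/US\cong G_U(\fa)$.

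A morphism $(X,Y)$ acts by $Y$ on the kernel of $U$. It therefore acts by $X$ on $S/US$, which matches its action on curves. This proves naturality in $U$, and naturality in $(B,\fb)$ is clear.
\end{proof}

\subsection{The structure of profinite Kisin modules}\label{subsec:structure}
Let $\gM$ be a profinite $\vphi$-module. Fitting's lemma, applied to its quotients of finite length, gives a functorial decomposition of $W$-modules
\[
\gM=D(\gM)\oplus\gM_{\nil}.
\]
Here $\vphi$ is bijective on $D(\gM)$ and topologically nilpotent on $\gM_{\nil}$. Both summands are exact functors of $\gM$. The second is an $\Sig$-submodule containing $J\gM$, and it is a profinite left $\A$-module. We have
\begin{equation}\label{eqn:nakayama}
D(\gM)=0\ \text{ and }\ \omega(\gM)=0\quad\Longrightarrow\quad\gM=0 .
\end{equation}
Indeed, a quotient of finite length is then generated by the image of $\vphi^n$ for every $n$, and $\vphi$ is nilpotent on it.

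Let $D$ be as in \S\ref{subsec:etale} and put $\gN:=D[[u_1,\dots,u_r]]$. Then $1\otimes\vphi$ is bijective on $\gN$, and $\gN_{\nil}=J\gN$. Let $U$ be a type indexed by $I$, and let $b$ be a null column in $J\gN$. We define $\gM_{U,b}$ by the exact sequence
\begin{equation}\label{eqn:MUb}
0\to\A^I\xrightarrow{\ a\mapsto(-ab,\,aU)\ }\gN\oplus\A^I\to\gM_{U,b}\to0 .
\end{equation}
So $\gM_{U,b}$ is generated by $\gN$ and a null column $e=(e_i)$ subject to $Ue=b$. It is an extension of $\gM_U$ by $\gN$.

On the first two terms of \eqref{eqn:MUb} the map $1\otimes\vphi$ is injective with cokernel $\Sig^I$, and the induced map between the cokernels is $E$. By the snake lemma $\gM_{U,b}$ is a smooth Kisin module with $\omega(\gM_{U,b})=R^I$. The first two terms are $u$-flat, and the map between them stays injective modulo $J$, where $U$ has constant term $p$. So $\gM_{U,b}$ is $u$-flat.

\begin{lemsub}\label{lem:present}
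Let $\gM$ be a profinite Kisin module, and let $R^I\to\omega(\gM)$ be a surjection. It is induced by a surjection of Kisin modules $\gM_{U,b}\to\gM$ which is bijective on $D$. If $\gM$ is smooth and $R^I\cong\omega(\gM)$, then $\gM_{U,b}\cong\gM$.
\end{lemsub}
\begin{proof}
Take $D=D(\gM)$. The module $\omega(\gM)$ is a quotient of $\gM_{\nil}$, so we can lift $\Sig^I\to\omega(\gM)$ to $\gM_{\nil}$ and extend it to $\A^I$. The resulting map $\gF:=\gN\oplus\A^I\to\gM$ is bijective on $D$, and it is surjective by \eqref{eqn:nakayama}. Lift the composite $\Sig^I\to\gM\xrightarrow{\psi}\vphi^*\gM$ to a map $\lambda:\Sig^I\to\vphi^*\gF$. The elements
\[
\rho_i:=Ee_i-(1\otimes\vphi)(\lambda(e_i))
\]
form a null family in the kernel of $\gF\to\gM$. This kernel lies in $\gF_{\nil}=J\gN\oplus\A^I$. So $\rho_i=(-b_i,U_i)$, where $b$ is a null column in $J\gN$ and the $U_i$ are the rows of a type $U$.

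We obtain a surjection $\gM_{U,b}\to\gM$. It commutes with $\psi$ on the image of $\Sig^I$, by the choice of $\lambda$. It also does so on the image of $1\otimes\vphi$, since $\psi\circ(1\otimes\vphi)=E$. These two images generate $\gM_{U,b}$.

In the last assertion, the kernel has $D=0$, and it has $\omega=0$ by the snake lemma. So it vanishes by \eqref{eqn:nakayama}.
\end{proof}

\begin{lemsub}\label{lem:kernel}
Let $0\to\gL_1\to\gL_0\to\gM\to0$ be an exact sequence of profinite Kisin modules with $\gL_0$ smooth and $\gM$ $u$-flat. Then $\gL_1$ is smooth, and $\gL_1/J\gL_1\to\gL_0/J\gL_0$ is injective.
\end{lemsub}
\begin{proof}
The long exact sequence of $\Tor$ gives the injectivity and shows that $\gL_1$ is $u$-flat. The map $1\otimes\vphi$ is injective on both $\gL_i$. Tensoring $0\to\vphi^*\gL_i\to\gL_i\to\omega(\gL_i)\to0$ with $W$, we see that $\Tor_1^\Sig(W,\omega(\gL_i))$ vanishes if and only if $\vphi$ is injective on $\gL_i/J\gL_i$. This holds for $i=0$, hence for $i=1$. So $\omega(\gL_1)$ is topologically free by \S\ref{subsec:profinite}.
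\end{proof}

\subsection{Smooth groups}\label{subsec:smooth}
Put $Q_{k'}:=W(k')[\frac1p][[u_1,\dots,u_r]]/\Sig_{k'}$. It is the direct sum of its constant terms $W(k')\otimes\Qp/\Zp$ and a submodule $Q^+_{k'}$. The latter is the module $Q_\fb$ of \S\ref{subsec:points} for $B=\Sig_{k'}$ and $\fb=JB$. For a smooth Kisin module $\gM$ we define a discrete $\Gamma$-module
\[
P(\gM):=\varinjlim_{k'}\Hom_{\Sig,\vphi}(\gM,Q_{k'}).
\]

\begin{propsub}\label{prop:smooth}
There is an anti-equivalence $G\mapsto\gM(G)$ from smooth formal $p$-groups to smooth Kisin modules, with $\gM(G_U)=\gM_U$ and $G(R^{\sh})=P(\gM(G))$. It is exact in both directions. The module of $G_k$, in the case $r=0$, is $\gM(G)/J\gM(G)$.
\end{propsub}
\begin{proof}
Write $\gM=\gM_{U,b}$ by Lemma~\ref{lem:present}. The submodule $\gN$ is functorial in $\gM$. Hence so is $\gM_U$, and so is $G_U$ by \eqref{eqn:transpose}. Let $\Lambda$ correspond to $D(\gM)$ as in \S\ref{subsec:etale}, and put
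\[
\cQ:=\varinjlim_{k'}\Hom_{\Sig,\vphi}(\A^I,Q_{k'}^+).
\]
In the category of discrete $\Gamma$-modules, $\cQ$ is a product of copies of $Q_0^{(I)}$, one for each nonconstant monomial. So it is injective. By Proposition~\ref{prop:points} we have an exact sequence
\begin{equation}\label{eqn:injective}
0\to G_U(R^{\sh})\to\cQ\xrightarrow{U}\cQ\to0 .
\end{equation}
We have $J\gN=\Hom_\Gamma(\Lambda,\varinjlim Q^+_{k'})$, with the topology of pointwise convergence. So a null column $b$ in $J\gN$ is the same as a $\Gamma$-map $b:\Lambda\to\cQ$.

A map $\gM\to Q_{k'}$ sends $D(\gM)$ into the constant terms and $\gM_{\nil}$ into $Q_{k'}^+$. Hence \eqref{eqn:MUb} gives
\begin{equation}\label{eqn:P}
P(\gM_{U,b})=\{(x,y)\in\Lambda\times\cQ:\ Uy=b(x)\}.
\end{equation}
This is the pullback of \eqref{eqn:injective} along $b$, an extension of $\Lambda$ by $G_U(R^{\sh})$. So $\gM\mapsto(G_U,P(\gM))$ is a contravariant functor to the category of pairs in Lemma~\ref{lem:pairs}. We show that it is an anti-equivalence.

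\emph{Essential surjectivity.} Let $P$ be an extension of $\Lambda$ by $G_U(R^{\sh})$. Since $\cQ$ is injective, the inclusion in \eqref{eqn:injective} extends to a map $s:P\to\cQ$. Then $Us$ factors through a map $b:\Lambda\to\cQ$, and $P\cong P(\gM_{U,b})$.

\emph{Full faithfulness.} Let $\gM'=\gM_{U',b'}$, with associated $\Lambda'$ and $\cQ'$. Fix a $\Gamma$-map $h:\Lambda\to\Lambda'$ and a morphism of types $U\to U'$, represented by $(X,Y)$. The maps $\gM'\to\gM$ which induce these two are given by $e'\mapsto Ye+c$. Here $c$ is a null column in $J\gN$, that is, $c\in\Hom_\Gamma(\Lambda,\cQ')$, and it is subject only to
\[
Xb+U'c=b'\circ h .
\]
The maps $P(\gM)\to P(\gM')$ which induce the same two are $(x,y)\mapsto(h(x),Yy+c(x))$ with $c\in\Hom_\Gamma(\Lambda,\cQ')$. By \eqref{eqn:P}, $c$ is subject to the same equation. Our functor matches the maps with the same $c$.

\emph{Reduction modulo $J$.} We have $\gM/J\gM=D(\gM)\oplus\gM_U/J\gM_U$, and $G_k$ is the product of the \'etale group $\Lambda$ and $G_{U\bmod J}$. These correspond to each other functorially.

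\emph{Exactness.} Consider a complex $0\to G'\to G\to G''\to0$ of smooth groups. It is exact if and only if it is exact on $\kbar$-points and on Lie algebras over $k$. One direction holds because torsors under $G'$ are formally smooth, and the other by the inverse function theorem. Dually, this says that the complex of modules is exact on $D$ and on $\omega$. This holds if the complex of modules is exact, by the snake lemma. Conversely, if it holds, then $1\otimes\vphi$ is bijective on the homology modules and these have $D=0$. So they vanish by \eqref{eqn:nakayama}.
\end{proof}

\begin{lemsub}\label{lem:flat}
A map $f:L_0\to L_1$ of smooth formal $p$-groups is faithfully flat if and only if $\gM(f)$ is injective modulo $J$. In that case $\gM(f)$ is injective with $u$-flat cokernel.
\end{lemsub}
\begin{proof}
For the first assertion we may assume $R=k$, by \S\ref{subsec:formal}(c). The cokernel of $f$ is then a smooth group. The kernel of $\gM(f)$ is a smooth module, because every profinite $k$-vector space is topologically free. So by Proposition~\ref{prop:smooth} both conditions say that there is no nonzero map $g$ from $L_1$ to a smooth formal $p$-group with $gf=0$.

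For a $u$-flat module $\gL$ we have $\gr_J\gL=(\gL/J\gL)[u_1,\dots,u_r]$, and $\gL$ is $J$-adically separated. So injectivity modulo $J$ implies injectivity. The long exact sequence of $\Tor$ shows that the cokernel is $u$-flat.
\end{proof}

\subsection{Flat groups: proof of Theorem~\ref{thm:main}}\label{subsec:flat}
Let $G$ be a flat formal $p$-group. By Lemma~\ref{lem:embed} and \S\ref{subsec:formal}, we can choose an exact sequence $0\to G\to L_0\to L_1\to0$ with $L_0$ and $L_1$ smooth. Put $\gL_i:=\gM(L_i)$ and
\[
\gM(G):=\gL_0/\gL_1 .
\]
This is $u$-flat by Lemma~\ref{lem:flat}. Conversely, by Lemmas~\ref{lem:present} and~\ref{lem:kernel}, every $u$-flat Kisin module is a quotient $\gL_0/\gL_1$ of smooth ones. The corresponding map $L_0\to L_1$ is faithfully flat by Lemma~\ref{lem:flat}, so its kernel is a flat formal $p$-group. Thus every $u$-flat module occurs.

\emph{Morphisms.} Let $G'$ be a second group, with resolution $L_0'\to L_1'$. We use Deligne's description of maps between complexes of length two \cite[XVIII, 1.4]{SGA4}, in the following form. A \emph{bridge} is a factorization
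\[
L_0\times L_0'\xrightarrow{\alpha}B\to L_1\times L_1'
\]
of the product map through a smooth formal $p$-group $B$, such that $0\to L_0'\to B\to L_1\to0$ is exact.

A map $f:G\to G'$ gives the bridge $B_f:=(L_0\times L_0')/\mathrm{graph}(f)$. Conversely, in any bridge $\alpha$ sends $G$ into $\ker(B\to L_1)=L_0'$; call this map $-f$. Its composite with $L_0'\to L_1'$ is zero, so $f$ lands in $G'$. The induced map $B_f\to B$ is a map of extensions of $L_1$ by $L_0'$, hence an isomorphism. So $\Hom(G,G')$ is the set of isomorphism classes of bridges.

By Proposition~\ref{prop:smooth}, a bridge is the same as a factorization
\[
\gL_1\oplus\gL_1'\to\gB\to\gL_0\oplus\gL_0'
\]
of the inclusion through a smooth module $\gB$, such that $0\to\gL_1\to\gB\to\gL_0'\to0$ is exact. Such a $\gB$ injects into $\gL_0\oplus\gL_0'$. It is the preimage of the graph of $-g$ for a unique map $g:\gM(G')\to\gM(G)$. Conversely, the preimage of any such graph is a Kisin module and an extension of $\gL_0'$ by $\gL_1$, so it is smooth. We obtain a bijection
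\[
\Hom(G,G')\to\Hom(\gM(G'),\gM(G)),\qquad f\mapsto\gM(f):=g .
\]

\emph{Functoriality.} Say that $f$ \emph{extends} if it is the restriction of a map $L_0\to L_0'$. In that case $\gM(f)$ is induced by $\gL_0'\to\gL_0$. If $f$ or $f'$ extends, we get a map $B_{f'f}\to B_{f'}$ or $B_f\to B_{f'f}$, which shows that $\gM(f'f)=\gM(f)\gM(f')$.

In general, embed $G$ in $L_0\times L_0'$ by $(1,f)$. Let $\iota$ be the identity of $G$, viewed as a map from this resolution to the original one. Both $\iota$ and $f\iota$ extend. The case already treated shows that $\gM(\iota)$ is inverse to $\gM(\iota^{-1})$, and that
\[
\gM(\iota)\gM(f'f)=\gM(f'f\iota)=\gM(f\iota)\gM(f')=\gM(\iota)\gM(f)\gM(f').
\]
So $\gM$ is an anti-equivalence, independent of the resolutions up to canonical isomorphism. Taking $L_1=0$ shows that it extends Proposition~\ref{prop:smooth}.

\emph{Exactness.} Let $0\to G'\to G\to G''\to0$ be exact, and embed $G$ in a smooth $L$. Then $G''$ embeds in $L/G'$ with quotient $L/G$. The inclusions $\gM(L/G)\subset\gM(L/G')\subset\gM(L)$ show that the sequence of modules is exact.

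Conversely, let $0\to\gM''\to\gM\to\gM'\to0$ be an exact sequence of $u$-flat modules. Write $\gM=\gL/\gL_2$ and $\gM'=\gL/\gL_1$ with $\gL$ smooth. By Lemmas~\ref{lem:kernel} and~\ref{lem:flat} we get faithfully flat maps of smooth groups $L\to L_1\to L_2$. Our three groups are the kernels of $L\to L_1$, $L\to L_2$ and $L_1\to L_2$, so they form an exact sequence.

\emph{The remaining assertions.} For smooth groups, \eqref{main:smooth} follows from \S\ref{subsec:lie}, and \eqref{main:points} follows from Proposition~\ref{prop:smooth} on taking $\Gamma$-invariants. The general case follows from a resolution, since $\omega$ is right exact and both sides of \eqref{main:points} are left exact.

For \eqref{main:pdiv}, a $p$-divisible group over $R$ is the same as a smooth formal group of finite dimension on which $p$ is faithfully flat and for which $G(\kbar)\cong(\Qp/\Zp)^h$ with $h$ finite. By Lemma~\ref{lem:flat}, this means that $\gM=\gM_{U,b}$ with $I$ finite, $D(\gM)$ finite free over $W$, and $p$ injective on $\gM_U/J\gM_U$. If these conditions hold, then $\Tor_1^\Sig(k,\gM_U)=0$, so $U$ is injective on $k[[T]]^I$. Its cokernel has finite length, since $k[[T]]$ is a noncommutative discrete valuation ring. So $\gM_U$ is finite free by Nakayama's lemma, and so is $\gM$.

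Conversely, let $\gM$ be finite free. Then $1\otimes\vphi$ is injective, also modulo $J$, because $\psi\circ(1\otimes\vphi)=E$. So $\gM$ is smooth by \S\ref{subsec:profinite}, and the three conditions are clear. \qed

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
Apply Lemma~\ref{lem:present} to $\gM(G)$ and a map $R^I\to\omega_G$ which is bijective modulo $\m$. Let $L$ correspond to $\gM_{U,b}$. Then $G\subset L$ and $\Lie G_k=\Lie L_k$. The module of $L/G$ has $D=0$, so $L/G$ is connected and $G(\kbar)=L(\kbar)$.
\end{proof}

\subsection{Galois representations: proof of Proposition~\ref{prop:galois}}
For $t\geq0$ let $\fb_t:=[\pi^\flat]^{1/p^t}\Ainf$. The pair $(\Ainf,\fb_t)$ satisfies the hypotheses of \S\ref{subsec:points}, and the image of $\fb_t$ in $\fo_C$ is $\pi^{1/p^t}\fo_C$. The ring $B_t:=W(\kbar)\oplus\fb_t$ is an $\Sig$-subalgebra of $\Ainf$ stable under $\vphi$ and $\Gal(\overline K/K_\infty)$. Put
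\[
Q(t):=\varprojlim_N\big((B_t/\fb_t^N)\otimes\Qp/\Zp\big)=Q_0\oplus Q_{\fb_t}.
\]
Write $\gM=\gM(G)=\gM_{U,b}$ with $I$ finite. As in \eqref{eqn:P}, we have
\[
\Hom_{\Sig,\vphi}(\gM,Q(t))=\{(x,y)\in\Lambda\times Q_{\fb_t}^I:\ Uy=b(x)\}.
\]
By Proposition~\ref{prop:points} this is an extension of $\Lambda$ by $G^0(\pi^{1/p^t}\fo_C)$. It receives a map of extensions from $P(\gM)=G(R^{\sh})$. So it is the pushout of $G(R^{\sh})$ along $G^0(R^{\sh})\to G^0(\pi^{1/p^t}\fo_C)$.

The group $G(\fo_C)$ is likewise the pushout of $G(R^{\sh})$ along $G^0(R^{\sh})\to G^0(\fo_C)$. Since $I$ is finite, $G^0(\fo_C)$ is the union of the $G^0(\pi^{1/p^t}\fo_C)$. Hence
\[
G(\fo_C)\cong\varinjlim_t\Hom_{\Sig,\vphi}(\gM,Q(t)),
\]
and by naturality this isomorphism is $\Gal(\overline K/K_\infty)$-equivariant.

Finally, $Q(t)[p^n]\cong B_t/p^n$ is an open subring of $W_n(\fo_C^\flat)$, and these subrings exhaust $W_n(\fo_C^\flat)$ as $t$ grows. The image of a continuous map $\gM\to W_n(\fo_C^\flat)$ has finite length modulo $\fb_0$, so it lies in one of them. This gives the formula for $G(\fo_C)[p^n]$. The formula for $T_p(G)$ follows by passing to the limit over $n$. \qed

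\end{document}
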